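# The Cox–Voinov law for droplets in Stokes flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a symmetric two-dimensional droplet on a flat solid, governed by the one- or two-phase Stokes equations with surface tension, Navier slip with slip length $\lambda$, and a fixed microscopic contact angle $\theta_{\rm Y}\in(0,\pi)$. Voinov and Cox predicted that the apparent contact angle $\Theta$ and the velocity $\dot a$ of the contact line satisfy $g(\Theta)-g(\theta_{\rm Y})=\dot a\,(\ln\frac1\lambda+O(1))$ with an explicit function $g$. Rigorous results on this law have been confined to the lubrication approximation.

We prove the law for the time-dependent Stokes free-boundary problem, for all angles and viscosity ratios, and for advancing as well as receding contact lines. The initial data fill a neighborhood, of radius independent of $\lambda$, of an explicit family of profiles with arbitrary apparent angle. The solutions are global, and their contact points follow the quasi-static evolution up to an error $O(1/\ln\frac1\lambda)$, uniformly in time. The main step is a resolvent estimate that is uniform in the slip length.

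## 1. Introduction

### 1.1. The droplet as a classical free-boundary problem

A droplet occupies a domain in the upper half-plane, bounded by the solid and by an interface $\Gamma(t)$. We choose units in which its area, its viscosity, and the surface tension equal one. The viscosity $\eta$ is $1$ in the droplet and $\Lambda\ge0$ outside. If $\Lambda=0$, there is no outer fluid. With the stress $\mathbb T=\eta(\nabla u+\nabla u^{\mathsf T})-P\,\mathrm{Id}$, the problem reads

$$
\begin{aligned}
&\operatorname{div}\mathbb T=0,\quad \operatorname{div}u=0&&\text{in each fluid},\\
&u_2=0,\quad u_1=\lambda\,\partial_2u_1&&\text{on the solid},\\
&u\text{ is continuous},\quad(\mathbb T_{\rm in}-\mathbb T_{\rm out})n=-\kappa n&&\text{on }\Gamma,\\
&\text{normal velocity of }\Gamma=u\cdot n&&\text{on }\Gamma,\\
&\text{contact angle}=\theta_{\rm Y}&&\text{at the contact points}.
\end{aligned}\tag{1.1}
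$$

Here $n$ points out of the droplet, the curvature $\kappa$ is positive for convex droplets, and $\theta_{\rm Y}\in(0,\pi)$ is Young's angle. We require finite dissipation, that is, $\nabla u\in L^2$ in the fluids and $u\in L^2$ on the solid. The droplet and the flow are symmetric about the vertical axis, so that the contact points are $(\pm a(t),0)$.

Without slip, a moving contact line dissipates energy at an infinite rate [HS]. The limit $\lambda\downarrow0$ is therefore singular. It is also the physically relevant regime, since slip lengths are typically molecular [BEIMR].

### 1.2. Microscopic and apparent contact angle

Viscous stresses bend the interface on all scales between $\lambda$ and $1$. The observed angle $\Theta$ thus differs from $\theta_{\rm Y}$. The asymptotic expansions of Voinov [Vo], Hocking and Rivers [HR], and Cox [Cox] predict

$$
g(\Theta)-g(\theta_{\rm Y})=\dot a\,\big(L+O(1)\big),\qquad L:=\ln\tfrac1\lambda,\qquad g(\theta):=\int_0^\theta\frac{\mathrm d\tilde\theta}{f(\tilde\theta)}.\tag{1.2}
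$$

With $\hat\theta=\pi-\theta$, $A(\theta)=\theta-\sin\theta\cos\theta$, and $\Delta(\theta)=\theta^2-\sin^2\theta$, Cox's function is

$$
f(\theta)=\frac{2\sin\theta\,\big[\Delta(\hat\theta)+2\Lambda(\theta\hat\theta+\sin^2\theta)+\Lambda^2\Delta(\theta)\big]}{A(\theta)\Delta(\hat\theta)+\Lambda A(\hat\theta)\Delta(\theta)}>0.\tag{1.3}
$$

For small angles $g(\theta)\approx\theta^3/9$, which gives the familiar cubic law.

The rigorous results on (1.2) concern the thin-film equation, the small-slope approximation of (1.1).

- Giacomelli and Otto [GO] obtained the logarithmically corrected spreading rate up to constants.
- Delgadino and Mellet [DM] studied the quasi-static limit in complete wetting. They proved the velocity law as an inequality, and as an identity under additional assumptions.
- Giacomelli, Gnann, and Otto [GGO] proved the law for traveling waves in complete wetting. Gnann and Wisse [GW] proved it for the partial-wetting waves of Chiricotto and Giacomelli [CG].

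For recent formal results see [KV]. Gnann and Wisse point to three questions beyond their analysis: whether solutions other than traveling waves obey the law, how to match it rigorously to a bulk solution, and whether it holds for Stokes flow. The present paper addresses the three questions together.

The theory of (1.1) itself has been developed at fixed slip length. Stationary problems are treated in [So, BGKMRS]. Stability of equilibria is known when the fixed angle is replaced by a dissipative relaxation law [GT, TW, Ya, GTY]. For a fixed angle, Gnann, Knüpfer, Lam, Masmoudi, and Sauer [GKLMS] recently proved local well-posedness near a one-phase wedge, for small angles and under two compatibility conditions. They leave the Cox–Voinov regime open.

## 2. Setting and main result

### 2.1. Coordinate transformation

We denote the polar angle by $y$, write the droplet as $\{r<R(t,y)\}$, and use the unknown $\rho:=R^2/2$. By symmetry it suffices to consider $y\in I:=(0,\pi/2)$. Profiles, velocities, and forces are extended evenly across $\pi/2$. Primes denote $y$-derivatives, and integrals without limits are over $I$. We set

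$$
a=\sqrt{2\rho(0)},\qquad p:=\frac{\rho'}{2\rho}=:-\cot\vartheta .
$$

Thus $\vartheta(y)\in(0,\pi)$ is the angle between the interface and the ray, and $\vartheta(y)-y$ is the inclination of the interface. The area and contact-angle conditions become linear:

$$
\int\rho=\tfrac12,\qquad\rho'(0)=-2\cot\theta_{\rm Y}\,\rho(0).\tag{2.1}
$$

The length element is $\mathfrak l\,\mathrm dy$ and the normal velocity is $\partial_t\rho/\mathfrak l$, where

$$
\mathfrak l(\rho,\rho')=\Big(2\rho+\frac{\rho'^2}{2\rho}\Big)^{1/2},\qquad
\kappa(\rho)=\mathfrak l_\rho-(\mathfrak l_{\rho'})',\qquad \mathfrak l_{\rho'\rho'}=\frac{\sin^3\vartheta}{R^3}.\tag{2.2}
$$

Fix an even cutoff $\zeta\in C_c^\infty(-\frac12,\frac12)$ that equals $1$ on $[-\frac14,\frac14]$ and is nonincreasing on $[0,\infty)$. Fix also a real $b\in C_c^\infty(1,\frac32)$ with $\int b=1$. Put

$$
d:=y+\lambda,\qquad \Pi V:=V-b\int V,\qquad QF:=F-\int bF .
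$$

### 2.2. The Cox–Voinov law in the new coordinates

The circular cap of unit area with contact points $\pm a$ has the profile

$$
\rho_a^\circ=\tfrac{a^2}2\exp\big(-2\operatorname{arsinh}(\cot\Theta\sin y)\big),\qquad a^2=\frac{\sin^2\Theta}{\Theta-\sin\Theta\cos\Theta}.
$$

The second relation defines the **apparent contact angle** $\Theta=\Theta(a)$, a diffeomorphism of $(0,\infty)$ onto $(0,\pi)$ with negative derivative. The equilibrium half-width $a_{\rm Y}$ is given by $\Theta(a_{\rm Y})=\theta_{\rm Y}$.

Following the intermediate asymptotics of [Cox], we define a velocity $U(a)$ and an angle $\vartheta_a(y)$, $0\le y\le\frac12$, by

$$
U(a):=\frac{g(\Theta(a))-g(\theta_{\rm Y})}{L},\qquad g(\vartheta_a):=g(\theta_{\rm Y})+U(a)\ln\Big(1+\frac y\lambda\Big).\tag{2.3}
$$

For $\lambda\le\frac12$, the angle $\vartheta_a$ lies between $\theta_{\rm Y}$ and $\Theta$. The **Cox–Voinov profile** is

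$$
\rho_a:=\rho_a^\circ+\Pi\Big[a^2\int_0^y\zeta\,(\cot\Theta-\cot\vartheta_a)\Big].\tag{2.4}
$$

It satisfies (2.1), has half-width $a$, and differs from the cap by $O(1/L)$ in the maximum norm.

### 2.3. Function spaces

For $j\ge0$ let $I_j:=(2^{-j-1},2^{-j+1})$, and let $|v|_j$ be the $C^{2,1/2}$ norm of $v(2^{-j}\,\cdot)$ on $(\frac12,2)$. Define $J$ by $2^{-J-1}<\lambda\le2^{-J}$. For a velocity $V$, and for a force $F=G'$ with $G(0+)=0$, set

$$
\mathsf v_j(V):=|yV'|_j+\mathbf 1_{j\le J}\sup_{I_j}|V|,\qquad
\mathsf f_j(F):=|yF|_j+\mathbf 1_{j\ge J}\sup_{I_j}|G|.
$$

We sum in $\ell^1$ above the slip length and in $\ell^2$ below it:

$$
\|\gamma\|_{\mathfrak s}:=\sum_{j\le J}\gamma_j+\Big(\sum_{j>J}\gamma_j^2\Big)^{1/2}.
$$

The Banach spaces $X_0$, $Z$, $X_1$ are defined by the norms

$$
\|V\|_{X_0}:=\|\mathsf v(V)\|_{\mathfrak s},\qquad\|F\|_Z:=\|\mathsf f(F)\|_{\mathfrak s},\qquad\|w\|_{X_1}:=\|w\|_{C^1(\bar I)}+\|w''\|_Z .
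$$

In particular $\|w\|_{X_1}\le C\|w\|_{C^5[0,\pi]}$ with $C$ independent of $\lambda$.

A **solution** is a positive function $\rho\in C([0,\infty)\times\bar I)\cap C^1((0,\infty);X_1)$ satisfying (2.1), together with a flow of finite dissipation for each $t>0$, such that (1.1) holds classically away from the contact points. Its distance from the Cox–Voinov profile is

$$
E(t):=\|\rho(t)-\rho_{a(t)}\|_{X_1}.
$$

### 2.4. The main result

**Theorem 2.1.** *Let $\theta_{\rm Y}\in(0,\pi)$ and $\Lambda\ge0$, and let $\mathcal K\subset(0,\infty)$ be a compact interval containing $a_{\rm Y}$. There are positive constants $\lambda_0,\delta_0,\delta_1,c,C$, depending only on $\theta_{\rm Y},\Lambda,\mathcal K$, with the following property. Suppose that $0<\lambda<\lambda_0$ and that the initial profile lies in $X_1$, satisfies (2.1), and has $a(0)\in\mathcal K$ and $E(0)\le\delta_0$.*

*(a) Problem (1.1) has a global solution, and for all $t>0$*

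$$
E(t)+\min\{t,1\}\,\|\partial_t\rho(t)\|_{X_1}\le C\big(|U(a(t))|+e^{-ct}E(0)\big)\le\delta_1 .\tag{2.5}
$$

*It is the only solution for which the left-hand side stays below $\delta_1$. It converges to equilibrium, with $\|\rho(t)-\rho^\circ_{a_{\rm Y}}\|_{X_1}\le Ce^{-ct/L}$.*

*(b) For $t\ge1$ one has $|\dot a|\le C/L$, and the Cox–Voinov law holds:*

$$
\Big|g(\Theta(a))-g(\theta_{\rm Y})-\dot a\ln\frac1\lambda\Big|\le C\big(|\dot a|+e^{-ct}E(0)\big).\tag{2.6}
$$

*It also holds on every smaller scale. For $0\le y\le\frac12$,*

$$
\Big|g(\vartheta(t,y))-g(\theta_{\rm Y})-\dot a\ln\Big(1+\frac y\lambda\Big)\Big|\le C\big(y+|\dot a|+e^{-ct}E(0)\big).\tag{2.7}
$$

*(c) Let $\bar a$ solve $\frac{\mathrm d\bar a}{\mathrm d\tau}=g(\Theta(\bar a))-g(\theta_{\rm Y})$ with $\bar a(0)=a(0)$. Then*

$$
\sup_{t\ge0}\,|a(t)-\bar a(t/L)|\le C/L .
$$

Neither the angles nor their difference need be small. Since $\mathcal K$ is arbitrary, the droplet may start at any apparent angle in $(0,\pi)$ and spread or retract over a macroscopic distance.

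The radius $\delta_0$ does not depend on $\lambda$. The data may therefore violate (2.7) by a fixed amount, and the flow restores the law long before the contact line has moved appreciably. In particular, every profile that satisfies (2.1) and lies in a fixed $C^5$ neighborhood of the equilibrium is admissible for all small $\lambda$ at once. No compatibility condition beyond (2.1) is needed. This is achieved with time weights, a possibility suggested in [GKLMS].

The theorem does not cover non-symmetric or three-dimensional droplets, nor data far from all profiles $\rho_a$. It bounds the $O(1)$ term in (1.2), the counterpart of the constant $B$ in [GW], but does not identify it.

### 2.5. Outline

In §3 we reduce (1.1) to an equation on $I$ and extract the leading part of the viscous stress, uniformly in $\lambda$. The estimates come from weighted energy inequalities rather than corner expansions, which is why all angles can be treated. In §4 we prove the resolvent estimate for the linearization at $\rho_a$. Theorem 2.1 is proved in §5. Appendix A contains the classical wedge flow.

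## 3. The Stokes flow near the contact line

### 3.1. Preliminaries

Functions may be complex-valued, and $\lambda$ is small. Constants in $\lesssim$ and $\simeq$ are independent of $\lambda$ and of dyadic indices. For a nonnegative sequence put

$$
\gamma_j^*:=\sum_{k\ge0}2^{-\alpha|j-k|}\gamma_k .
$$

The exponent $\alpha\in(0,\frac12)$ is independent of $\lambda$ and is decreased finitely often, so we may use $\gamma^{**}\lesssim\gamma^*$. The map $\gamma\mapsto\gamma^*$ is bounded for $\|\cdot\|_{\mathfrak s}$. It is also bounded on $\ell^2$ with any weight satisfying $\omega_j/\omega_k\lesssim2^{\alpha|j-k|/2}$.

We need two weaker versions of $\mathsf v_j$.

- $\mathsf w_j(V)$ is defined like $\mathsf v_j(V)$, with $C^{1,1/2}$ in place of $C^{2,1/2}$.
- $\mathsf o_j(V)$ is the root mean square over $I_j$ of $V$ if $j\le J$, and of $V$ minus its mean if $j>J$.

By interpolation, $\mathsf w_j\le\delta\mathsf v_j+C_\delta\mathsf o_j$ for every $\delta>0$.

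For $F=G'\in Z$ and $W\in X_0$ we define the bilinear pairing

$$
\langle F,W\rangle:=\int_{2^{-J}}^{\pi/2}FW+(GW)(2^{-J})-\int_0^{2^{-J}}GW',\qquad|\langle F,W\rangle|\lesssim\sum_j\mathsf f_j(F)\,\mathsf v_j(W).\tag{3.1}
$$

For bounded $W$ it is the improper integral $\int FW$. If $\mathsf v_j(W)\lesssim2^{-(j-J)_+}$, then $|\langle F,W\rangle|\lesssim\|F\|_Z$.

For $j>J$ we have $\sup_{I_j}|V|\lesssim\sum_{J\le k\le j}\mathsf w_k(V)$. Hence

$$
2^{-(j-J)_+/2}\sup_{I_j}|V|\lesssim\mathsf w_j^*(V),\qquad\|V/d\|_Z\lesssim\|V\|_{X_0}.\tag{3.2}
$$

For $w\in X_1$ we have $\mathsf v_j(w-w(0))\lesssim2^{-j}\|w\|_{X_1}$. Summing over all $j$, and over $J/2\le j\le J$, gives respectively

$$
\|w-w(0)\|_{X_0}\lesssim\|w\|_{X_1},\qquad L|w(0)|\lesssim\|w\|_{X_0}+L^{-1}\|w\|_{X_1}.\tag{3.3}
$$

Moreover $\|1\|_{X_0}\simeq L$, and the embedding $X_1\subset X_0$ is compact.

The functions with $\|v\|_\infty+\|v'\|_Z<\infty$ form an algebra that is stable under analytic substitutions, with uniform bounds. By (2.2), $\kappa:X_1\to Z$ is therefore holomorphic and uniformly bounded near bounded sets of real profiles that stay away from zero.

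We call $\omega=e^\varphi$ **$\beta$-flat**, for $\beta\le1$, if $\varphi$ is smooth, is constant for $y\ge1$, and satisfies $|(d\partial_y)^i\varphi|\le\beta$ for $1\le i\le4$. With $\omega_j:=|\omega(2^{-j})|$ we then have $\omega_j/\omega_k\le2^{\beta|j-k|}$ and

$$
\mathsf v_j(\omega V)\lesssim\omega_j\mathsf v_j^*(V),\qquad\mathsf o_j(\omega V)\lesssim\omega_j\mathsf o_j^*(V),\qquad\mathsf f_j(\omega F)\lesssim\omega_j\mathsf f_j^*(F).\tag{3.4}
$$

For $j<J$ this is the product rule. For $j\ge J$ one uses $|y\omega'|_j\lesssim2^{J-j}\omega_j$, the telescoping that led to (3.2), and the identity $\int_0^y\omega F=\omega G-\int_0^y\omega'G$.

### 3.2. Reformulation on a strip

In the rest of §3, $\rho$ lies in a complex $X_1$-neighborhood of the set of real profiles with $\|\rho\|_{X_1}\le M$ and $\rho\ge1/M$. The radius of the neighborhood is small and depends only on $M$ and $\Lambda$.

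Put $r=e^xR(y)$ and write the stream function as $\psi=e^x\Phi(x,y)$, with radial velocity $r^{-1}\partial_y\psi|_r$. The right half of the fluid region becomes $S=\mathbb R\times I$, or $S=(-\infty,0)\times I$ if $\Lambda=0$. The interface is $\{x=0\}$ and the contact point is the origin. The kinematic condition reads $\Phi(0,y)=\int_0^y\partial_t\rho$.

Let $\partial_*:=\partial_y-p(\partial_x+1)$. The polar components of $\nabla u+\nabla u^{\mathsf T}$ are $\pm2(rR)^{-1}\partial_x\partial_*\Phi$ on the diagonal and $(rR)^{-1}(\partial_*^2-\partial_x^2+1)\Phi$ off it. The dissipation form is therefore

$$
\begin{aligned}
\mathfrak D(\Phi,\chi)={}&\int_S\frac{\eta}{2\rho}\Big[4\,\partial_x\partial_*\Phi\;\partial_x\partial_*\chi+(\partial_*^2-\partial_x^2+1)\Phi\;(\partial_*^2-\partial_x^2+1)\chi\Big]\\
&+\frac1{\lambda R(0)}\int_{\{y=0\}}\eta\,e^x\,\Phi_y\chi_y\,\mathrm dx .
\end{aligned}
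$$

For $\Sigma\subset S$ let

$$
\|\Phi\|_\Sigma^2:=\int_\Sigma\Big(|\nabla^2\Phi|^2+|\nabla\Phi|^2+\frac{|\Phi|^2+|\Phi_x|^2}{y^2}\Big)+\frac1\lambda\int_{\bar\Sigma\cap\{y=0\}}e^x|\Phi_y|^2\,\mathrm dx .
$$

Let $\mathcal H$ consist of all $\Phi$ with $\|\Phi\|_S<\infty$ that vanish for $y\in\{0,\pi/2\}$. Let $\mathcal H_0$ be the subspace on which also $\Phi(0,\cdot)=0$. Since $|p|+|yp'|\lesssim1$, the form $\mathfrak D$ is bounded on $\mathcal H$. It is also coercive:

$$
\operatorname{Re}\mathfrak D(\Phi,\bar\Phi)\gtrsim\|\Phi\|_S^2 .\tag{3.5}
$$

To see this for real $\rho$, reflect $u$ in both axes. The reflected domain is the plane, or is star-shaped with respect to a fixed disc, and the symmetries exclude rigid motions. Korn's inequality thus bounds $\|\nabla u\|_{L^2}$. Each component of $u$ vanishes on one axis, so Poincaré's inequality bounds $u/r$ and $\psi/r^2$ in $L^2$. This controls all derivatives of $\Phi$ up to order two, except for the term $p'(\Phi_x+\Phi)$ in $\Phi_{yy}$. Hardy's inequality in $y$ bounds that term and the weighted terms of the norm. For complex $\rho$, (3.5) follows by perturbation.

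Let $s:=|(x,y)|$, $S_0:=S\cap\{s>\frac12\}$, and $S_j:=S\cap\{s\in I_j\}$ for $j\ge1$. No nonzero affine function vanishes on both axes. Hence Poincaré's inequality, and Hardy's inequality along arcs, give

$$
\int_{S_j}\Big(\frac{|\nabla\chi|^2}{s^2}+\frac{|\chi|^2}{s^2y^2}\Big)\lesssim\int_{S_j}|\nabla^2\chi|^2\qquad\text{for }\chi\in\mathcal H_0,\ j\ge1 .\tag{3.6}
$$

The next lemma is a Saint-Venant principle, proved by Agmon's weight method [Ag].

**Lemma 3.1.** *If $\Phi\in\mathcal H_0$ and $|\mathfrak D(\Phi,\chi)|\le\sum_k\gamma_k\|\chi\|_{S_k}$ for all $\chi\in\mathcal H_0$, then $\|\Phi\|_{S_j}\lesssim\gamma_j^*$.*

*Proof.* Choose $\omega(s)$, constant for $s\ge1$, with $\omega\simeq2^{-\alpha|k-j|}$ on $S_k$ and $|s\partial_s\omega|+|s^2\partial_s^2\omega|\lesssim\alpha\omega$. By (3.6),

$$
\mathfrak D(\Phi,\omega^2\bar\Phi)=\mathfrak D(\omega\Phi,\omega\bar\Phi)+O(\alpha)\|\omega\Phi\|_S^2 .
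$$

For small $\alpha$, (3.5) yields $\|\omega\Phi\|_S^2\lesssim\gamma_j^*\|\omega\Phi\|_S$. ∎

### 3.3. The normal-stress operator

For $V\in X_0$ let $\phi(y):=\int_0^y\Pi V$, and let $m(s):=\int_0^1V(\tau s)\,\mathrm d\tau$ for $s\le1$. The function

$$
\mathsf EV:=\zeta(s)\,\zeta(x/d)\,y\,m(s)+\zeta(x)(1-\zeta(y))\,\phi(y)
$$

equals $\phi$ on the interface. On $I_j$ we have $|sm'|+|s^2m''|+2^{-(j-J)_+/2}|m|\lesssim\mathsf w_j^*(V)$. For $s<\lambda/4$ we have $\mathsf EV=ym(s)$, whose second derivatives involve only $m'$ and $m''$. For $s>\lambda$ the function $\mathsf EV$ vanishes near the solid. It follows that $\|\mathsf EV\|_{S_j}\lesssim\mathsf w_j^*(V)$.

By (3.5) there is a unique $\Phi_V\in\mathsf EV+\mathcal H_0$ with $\mathfrak D(\Phi_V,\chi)=0$ for all $\chi\in\mathcal H_0$. Lemma 3.1 gives

$$
\|\Phi_V\|_{S_j}\lesssim\mathsf w_j^*(V).\tag{3.7}
$$

For real $\rho$, this is the Stokes flow with normal velocity $\Pi V/\mathfrak l$ that satisfies the slip condition and the tangential stress balance.

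Away from the origin, $\Phi_V$ is regular up to each side of the interface. If $\chi\in\mathcal H$ vanishes near the origin, Green's formula gives

$$
\mathfrak D(\Phi_V,\chi)=-\int N'\,\chi(0,\cdot),
$$

where $N'$ is a third-order boundary expression in $\Phi_V$. For real $\rho$, $N=n\cdot(\mathbb T_{\rm in}-\mathbb T_{\rm out})n$. We fix the free pressure constant by $\int bN=\int V$ and set $\mathcal A(\rho)V:=N$. Problem (1.1) is then equivalent to (2.1) together with

$$
\mathcal A(\rho)\,\partial_t\rho+Q\kappa(\rho)=0 .\tag{3.8}
$$

**Proposition 3.2.** *The operator $\mathcal A=\mathcal A(\rho):X_0\to Z$ is uniformly bounded and holomorphic in $\rho$. Moreover,*

$$
\mathsf f_j(\mathcal AV)\lesssim\mathsf v_j^*(V),\qquad\langle\mathcal AV,W\rangle=\mathfrak D(\Phi_V,\Phi_W)+\int V\int W .\tag{3.9}
$$

*For real $\rho$,*

$$
\sum_j\mathsf o_j(V)^2\lesssim\langle\mathcal AV,\bar V\rangle .\tag{3.10}
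$$

*If $\omega$ is $\beta$-flat and $\beta$ is small, then*

$$
\big|\langle\mathcal A(\omega^{-1}V),\omega W\rangle-\langle\mathcal AV,W\rangle\big|\lesssim\beta\,\|\mathsf v(V)\|_{\ell^2}\|\mathsf v(W)\|_{\ell^2}.\tag{3.11}
$$

*Proof.* *Step 1: local estimate.* Let $c_j:=\mathbf 1_{j>J}\,m(2^{-j})$. Consider

$$
\tilde\Phi:=2^j(\Phi_V-c_jy)(2^{-j}\,\cdot)\tag{3.12}
$$

on a fixed neighborhood of $\{0\}\times[\frac12,2]$ that does not meet the solid. Where necessary, reflect $\Phi_V$ oddly across $y=\pi/2$. By (3.6) and (3.7), the $H^2$ norm of $\tilde\Phi$ is $\lesssim\mathsf w_j^*(V)$. Its trace on the interface has $C^{4,1/2}$ norm $\lesssim\mathsf v_j^*(V)$.

On each side, $\tilde\Phi$ solves a fourth-order elliptic equation with coefficients bounded in $C^{0,1/2}$. The remaining interface conditions are the tangential stress balance, with coefficients bounded in $C^{2,1/2}$, and continuity of $\tilde\Phi_x$ if $\Lambda>0$. The term $c_jy$ contributes inhomogeneities of size $2^{-j}|c_j|\lesssim\mathsf w_j^*(V)$.

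Coercivity implies the complementing condition, so the Schauder estimates [ADN] bound $\tilde\Phi$ in $C^{4,1/2}$ on each side. Thus $y^2N'$ has scaled $C^{1,1/2}$ norm $\lesssim\mathsf v_j^*(V)$ on $I_j$. Integrating from the support of $b$ gives

$$
|yN|_j\lesssim\sum_{k\le j}2^{k-j}\mathsf v_k^*(V)\lesssim\mathsf v_j^*(V).
$$

*Step 2: the primitive.* The functional $\mathsf T(W):=\mathfrak D(\Phi_V,\mathsf EW)+\int V\int W$ satisfies

$$
|\mathsf T(W)|\lesssim\sum_k\mathsf w_k^*(V)\,\mathsf w_k^*(W).\tag{3.13}
$$

It equals $\int NW$ if $W$ vanishes near $0$. Let $G$ be the primitive of $N$ with $G(\pi/2)=\mathsf T(1)$. Then $\mathsf T(W)=(GW)(\pi/2)-\int GW'$ for all $W$ that are constant near $0$.

Take $W=\zeta(2^jy)$ with $j\ge J$. Then (3.13) bounds an average of $G$ over $(2^{-j-2},2^{-j-1})$ by $C\mathsf v_j^*(V)$. Step 1 bounds the oscillation of $G$. Hence $\sup_{I_j}|G|\lesssim\mathsf v_j^*(V)$, and in particular $G(0+)=0$. Since the functions that are constant near $0$ are dense in $X_0$, (3.9) follows.

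By (3.9) and the Lax–Milgram construction, $\langle\mathcal A(\rho)V,W\rangle$ is holomorphic in $\rho$. A bounded map that is holomorphic against a separating family of functionals is holomorphic [AN].

*Step 3: coercivity.* On the interface, $\Pi V=\partial_y\Phi_V$. The trace and Poincaré inequalities bound its mean oscillation on $I_j$ by $C\|\Phi_V\|_{S_j}$. For $j\le J$ we have $2^j\le1/\lambda$, so the friction term controls the mean as well. Now (3.5) and (3.9) give (3.10).

*Step 4: commutator.* By (3.1), (3.4), and (3.9), the holomorphic function $\tau\mapsto\langle\mathcal A(\omega^{-\tau}V),\omega^\tau W\rangle$ is bounded by $C\|\mathsf v(V)\|_{\ell^2}\|\mathsf v(W)\|_{\ell^2}$ for $|\tau|\le\alpha/(2\beta)$. The Schwarz lemma gives (3.11). ∎

### 3.4. The stress of a moving contact line

Define

$$
h(\rho,\rho'):=\frac{f(\vartheta)\sin\vartheta}{2\rho}.
$$

Both terms in the following difference have $Z$-norm of order $L$.

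**Proposition 3.3.** *The holomorphic map $\mathcal R(\rho):=\mathcal A(\rho)1-\zeta\,h(\rho,\rho')/d$ satisfies $\|\mathcal R(\rho)\|_Z\lesssim1$.*

*Proof.* Put $\mathsf d_k:=|y\rho''|_k+2^{-k}+2^{-|k-J|/2}$, so that $\|\mathsf d\|_{\mathfrak s}\lesssim1$. We show that $\mathsf f_j(\mathcal R)\lesssim\mathsf d_j^*$. For $j\le8$ and for $j\ge J-8$, each term of $\mathcal R$ satisfies this bound separately, by (3.9). Fix $8<j<J-8$.

Let $\rho_j,p_j$ be the values at $y=2^{-j}$. Let $\mathfrak D^j$ be the principal part of the bulk integral in $\mathfrak D$, with coefficients frozen at these values. In the coordinates $(x+p_jy,y)$ it is the Stokes form with viscosity $\eta/(2\rho_j)$, and the interface is straight with angle $\vartheta(2^{-j})$.

Appendix A provides a solution $\Psi$ of the frozen problem that is homogeneous of degree one, equals $y$ on the interface, and has $\Psi=\Psi_y=0$ on the solid. Its normal stress is $h|_{y=2^{-j}}/y$, and $|\nabla^2\Psi|+|\Psi_x|/y\lesssim1/s$. Set

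$$
\Phi^\sharp:=\varsigma\Psi+(1-\varsigma)\,\mathsf E1,\qquad\varsigma:=\zeta(s)-\zeta(s/\lambda).
$$

Then $\Phi_1-\Phi^\sharp\in\mathcal H_0$.

Given $\chi\in\mathcal H_0$, let $\chi_1:=(\zeta(4s)-\zeta(s/4\lambda))\chi$. On its support $\Phi^\sharp=\Psi$. The rest $\chi-\chi_1$ is supported where $s\gtrsim1$ or $s\lesssim\lambda$, so

$$
|\mathfrak D(\Phi^\sharp,\chi-\chi_1)|\lesssim\sum_k\mathsf d_k\|\chi\|_{S_k}.
$$

By Green's formula, $\mathfrak D^j(\Psi,\chi_1)$ is the integral over the solid of $\partial_y\chi_1$ against a shear stress of size $1/|x|$. The friction term in the norm therefore gives

$$
|\mathfrak D^j(\Psi,\chi_1)|\lesssim\sum_{k\le J+1}(2^k\lambda)^{1/2}\|\chi\|_{S_k}\lesssim\sum_k\mathsf d_k\|\chi\|_{S_k}.
$$

Finally, by (3.6), $|(\mathfrak D-\mathfrak D^j)(\Psi,\chi_1)|\lesssim\sum_{k\ge1}\gamma_k\|\chi\|_{S_k}$, where

$$
\gamma_k:=2^k\big\|\,|p-p_j|+|\rho-\rho_j|+|yp'|+s\,\big\|_{L^2(S_k)}\lesssim\sum_n2^{-|n-k|/2}\sum_{i=\min(j,n)}^{\max(j,n)}\mathsf d_i .
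$$

Here we used that the part of $S_k$ with $y\in I_n$ has relative area $\lesssim2^{-|n-k|}$. Summing the geometric series gives $\gamma_j^*\lesssim\mathsf d_j^*$.

Lemma 3.1 now yields $\|\Phi_1-\Psi\|_{S_k}\lesssim\mathsf d_j^*$ for $|k-j|\le2$. After rescaling, the true and frozen coefficients differ near $\{0\}\times I_j$ by $O(\mathsf d_j^*)$ in the Hölder norms used in Step 1 above. The Schauder estimate for $\Phi_1-\Psi$ thus bounds the scaled $C^{1,1/2}$ norm of $y^2\mathcal R'$ on $I_j$ by $C\mathsf d_j^*$. Integrating from $y=1$ proves the claim. ∎

## 4. The linearized problem

From now on $a$ ranges over a fixed compact interval in $(0,\infty)$. We write

$$
U=U(a),\qquad\sigma:=\partial_a\rho_a,\qquad\mathcal A=\mathcal A(\rho_a).
$$

The notation $v=\mathcal O(\gamma)$ means $|(d\partial_y)^iv|\le C_i\gamma$ for all $i\ge0$.

### 4.1. The residual and the linearization

By (2.3), $g(\vartheta_a)=g(\Theta)+U\ln d$ and $\vartheta_a'=Uf(\vartheta_a)/d$. Hence $\xi:=\rho_a-\rho_a^\circ$ satisfies

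$$
\xi=\mathcal O(|U|),\qquad\xi'=\mathcal O\big(|U|(1+|\ln d|)\big),\qquad\xi''=\frac{a^2U\zeta f(\vartheta_a)}{d\sin^2\vartheta_a}+\mathcal O(|U|).\tag{4.1}
$$

Both $\rho_a''$ and $\sigma''$ are $\mathcal O(1+\frac1{Ld})$, and $\|\rho_a\|_{X_1}+\|\sigma\|_{X_1}\lesssim1$. Also $\sigma(0)=a$ and $\int\sigma=0$.

Keeping $a$, $U$, $\sigma$ fixed, define for $\rho$ near $\rho_a$

$$
\mathcal M(\rho):=\kappa(\rho)+aU\zeta\,h(\rho,\rho')/d,\qquad\mathcal N(\rho):=U\mathcal A(\rho)\sigma+Q\kappa(\rho),\qquad\mathcal L:=D\mathcal M(\rho_a).
$$

**Lemma 4.1.** *On an $X_1$-ball of fixed radius about $\rho_a$, the maps $\mathcal M$ and $\mathcal N$ are holomorphic and uniformly bounded with values in $Z$. Moreover,*

$$
\|\mathcal N(\rho_a)\|_Z+\|D\mathcal N(\rho_a)-Q\mathcal L\|_{X_1\to Z}\lesssim|U| .
$$

*Proof.* We have $|U|\,\|\zeta h/d\|_Z\lesssim1$ and

$$
\mathcal N(\rho)-Q\mathcal M(\rho)=U\big[a\mathcal R(\rho)+\mathcal A(\rho)(\sigma-a)\big].
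$$

The bracket is bounded by Proposition 3.3 and (3.3). Cauchy's estimate bounds its derivative. It remains to estimate $Q\mathcal M(\rho_a)$.

For $y\le\frac12$ we have $(\rho_a,\rho_a')=(a^2/2,-a^2\cot\vartheta_a)+\mathcal O(d)$. Thus (2.2) and (4.1) give

$$
\kappa(\rho_a)-\kappa(\rho_a^\circ)=-\frac{U\zeta f(\vartheta_a)\sin\vartheta_a}{a\,d}+\mathcal O\big(|U|(1+|\ln d|)\big).
$$

The first term cancels $aU\zeta h/d$ up to $\mathcal O(|U|)$. The errors have $Z$-norm $\lesssim|U|$, and $Q$ annihilates the constant $\kappa(\rho_a^\circ)$. ∎

By (2.2), $D\kappa(\rho_a^\circ)w=-(q^\circ w')'+q_0^\circ w$ with smooth coefficients independent of $\lambda$. Likewise, by (4.1),

$$
\mathcal Lw=-(qw')'+q_1w'+q_0w,\qquad q\simeq1,\quad q-q^\circ=\mathcal O\Big(\frac{1+|\ln d|}L\Big),\quad q_1,\ q_0-q_0^\circ=\mathcal O\Big(\frac1{Ld}\Big),\tag{4.2}
$$

and $q_1=0$ for $y\ge\frac12$.

The drift $q_1$ is small on each dyadic scale, but its integral can be of order one. We absorb it into the integrating factor $\mu:=\exp\big(-\int_0^y\frac{q_1}{2q}\big)$, which is $(C/L)$-flat and satisfies $\mu\simeq1$. Then

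$$
\mathcal L=\mathcal L_0+q_0,\qquad\mathcal L_0w:=-\mu^{-2}(\mu^2qw')'.
$$

Integrating from $\pi/2$ shows that $\mathcal L_0:X_1\to Z$ is onto, that its kernel consists of the constants, and that

$$
\|w\|_{X_1}\lesssim\|\mathcal L_0w\|_Z+\|w\|_{X_0}.\tag{4.3}
$$

By (3.2),

$$
\|(Q\mathcal L-\mathcal L_0)w\|_Z\lesssim\|w\|_{X_0}.\tag{4.4}
$$

The constraints (2.1) lead to the spaces $Y_0:=\{V\in X_0:\int V=0\}$ and

$$
Y_1:=\Big\{w\in X_1:\int w=0,\ w'(0)=-2\cot\theta_{\rm Y}\,w(0)\Big\},\qquad\|w\|_{Y_1}:=\|w\|_{X_1}+L|w(0)| .
$$

The direction $\sigma\in Y_1$ is a slow mode. We first damp it artificially, by setting

$$
\tilde{\mathcal L}w:=Q\mathcal L\Big(w-\frac{w(0)}a\sigma\Big)+\frac{w(0)}a\mathcal A\sigma .
$$

**Proposition 4.2 (uniform resolvent estimate).** *For $\operatorname{Re}z\ge0$, the operator $z\mathcal A+\tilde{\mathcal L}:Y_1\to QZ$ is invertible, and*

$$
|z|\,\|w\|_{X_0}+\|w\|_{Y_1}\lesssim\|(z\mathcal A+\tilde{\mathcal L})w\|_Z\tag{4.5}
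$$

*uniformly in $z$. Moreover, $\mathcal A:Y_0\to QZ$ has a uniformly bounded inverse.*

The proof occupies the rest of this section.

### 4.2. Large frequencies

**Lemma 4.3 (local regularity).** *Let $\operatorname{Re}\varepsilon\ge0$, $V\in X_1$, and $\mathcal AV+\varepsilon\mathcal L_0V=F$. Then, uniformly in $\varepsilon$,*

$$
\|\mathsf v(V)\|\lesssim\|\mathsf f(F)\|+\|\mathsf o(V)\| .
$$

*Here $\|\cdot\|$ is $\|\cdot\|_{\mathfrak s}$, or a weighted $\ell^2$ norm as in §3.1 with a bounded weight.*

*Proof.* It suffices to show

$$
\mathsf v_j(V)\lesssim\mathsf f_j^*(F)+\mathsf w_j^*(V),\tag{4.6}
$$

because interpolation then lets us absorb the last term.

Rescale as in (3.12), on a somewhat larger fixed neighborhood. Let $\tilde V$, $\tilde N$, $\tilde F$ be the rescalings of $V-c_j$, $2^{-j}\mathcal AV$, $2^{-j}F$, and let $\tilde\varepsilon:=2^j\varepsilon$. By (4.1), the elliptic problem for $\tilde\Phi$ now has coefficients bounded in $C^\infty$.

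We use the local parametrix for such problems [Hö, §20.1]. It expresses each boundary trace of the solution as a classical pseudodifferential operator applied to the localized boundary datum. The principal symbol is that of the half-plane problem. The error is smooth and is controlled by the $H^2$ norm of the solution and the smooth inhomogeneities, hence here by $\mathsf w_j^*(V)$.

For a flat interface with tangential and normal coordinates $(x_1,x_2)$, the solution with datum $e^{ikx_1}$ is $(1+|k||x_2|)e^{-|k||x_2|+ikx_1}$. Its normal stress is $2(1+\Lambda)|k|$ times its normal velocity. Write $\langle k\rangle=(1+k^2)^{1/2}$, let $\langle D\rangle$ be the corresponding Fourier multiplier, and put $\varkappa:=2(1+\Lambda)\mathfrak l^{-2}\simeq1$. For a cutoff $\chi$ equal to one on $[\frac12,2]$ we obtain

$$
\chi\tilde N=\varkappa\langle D\rangle(\chi\tilde V)+r_0,\qquad\|r_0\|_{C^{2,1/2}}\lesssim\mathsf w_j^*(V).
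$$

The constant of integration in passing from $N'$ to $N$ obeys this bound by (3.13), applied to a bump function $W$ on $I_j$.

Extend $\varkappa$ and $q$ to positive smooth functions on $\mathbb R$ with uniform bounds. The equation becomes

$$
\big(\varkappa\langle D\rangle+\tilde\varepsilon q\langle D\rangle^2\big)(\chi\tilde V)=\chi\tilde F-r_0+\tilde\varepsilon r_1,\qquad\|r_1\|_{C^{1,1/2}}\lesssim\mathsf w_j^*(V).
$$

Since $\operatorname{Re}\tilde\varepsilon\ge0$, the symbol $\mathfrak p:=(\varkappa\langle k\rangle+\tilde\varepsilon q\langle k\rangle^2)^{-1}$ is bounded in $S^{-1}_{1,0}$, and $\tilde\varepsilon\mathfrak p$ is bounded in $S^{-2}_{1,0}$, uniformly in $\tilde\varepsilon$. Applying $\mathfrak p(y,D)$ turns the operator on the left into the identity plus an operator of order $-1$, again uniformly. An operator of order $-i$ gains $i$ derivatives in non-integer Hölder spaces [Ta, Ch. 13, §8]. This bounds $\chi\tilde V$ in $C^{3,1/2}$ and proves (4.6). ∎

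**Lemma 4.4.** *There is $\varepsilon_0>0$, independent of $\lambda$, with the following property. If $\operatorname{Re}\varepsilon\ge0$, $0<|\varepsilon|\le\varepsilon_0$, $V\in Y_1$, and $\mathcal AV+\varepsilon\mathcal L_0V=F$, then $\|V\|_{X_0}\lesssim\|F\|_Z$.*

*Proof.* Let $K$ be the largest integer with $K\le J$ and $2^{-K}\ge|\varepsilon|$.

*Step 1: weighted energy.* Fix $0\le n\le K$ and a small $\beta>0$. Choose a positive $C\beta$-flat weight $\omega$ that is constant on $(0,2^{-K})$ and has $\omega_j\simeq2^{-\beta|\min(j,K)-n|}$. Put

$$
\mathcal E:=\sum_j\omega_j^2\mathsf v_j(V)^2+|\varepsilon|\int\omega^2|V'|^2,\qquad\mathcal S:=\sum_j\omega_j^2\mathsf f_j(F)^2,\qquad W:=\mu\omega V .
$$

By Lemma 4.3, (3.4), (3.10), and $\operatorname{Re}\varepsilon\ge0$,

$$
\mathcal E\lesssim\mathcal S+\Big|\langle\mathcal AW,\bar W\rangle+\varepsilon\int\mu^2q\omega^2|V'|^2\Big| .\tag{4.7}
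$$

Pair the equation with $\mu^2\omega^2\bar V$. The right-hand side is $O(\sqrt{\mathcal S\mathcal E})$. By (3.11), the first term on the left is $\langle\mathcal AW,\bar W\rangle+O(\beta+L^{-1})\mathcal E$. The second term is

$$
\varepsilon\int\mu^2q\omega^2|V'|^2+2\varepsilon\int\mu^2q\,\omega\omega'V'\bar V+\varepsilon\,(\mu^2q\omega^2V'\bar V)(0).
$$

On the support of $\omega'$ we have $y\ge2^{-K}\ge|\varepsilon|$, and $\int_{2^{-K}}^{\pi/2}\omega^2|V|^2y^{-1}\lesssim\mathcal E$. The middle term is therefore $O(\beta)\mathcal E$. For the last term we use $|V'(0)|\lesssim|V(0)|$ and

$$
|\omega V|^2(0)\lesssim\int|\omega V|^2+\int|\omega V|\,|(\omega V)'|\lesssim|\varepsilon|^{-1/2}\mathcal E .
$$

It is thus $O(|\varepsilon|^{1/2})\mathcal E$. Fix $\beta$ and $\varepsilon_0$ small. For large $L$, (4.7) gives $\mathcal E\lesssim\mathcal S$. The same proof applies to $\omega=1$.

*Step 2: summation.* Step 1 gives, for $n\le K$,

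$$
\mathsf v_n(V)\lesssim\sum_{j<K}2^{-\beta|j-n|}\mathsf f_j(F)+2^{-\beta(K-n)}\|\mathsf f(F)\|_{\ell^2}.
$$

We sum over $n$ and add the estimate for $\omega=1$:

$$
\sum_{n\le K}\mathsf v_n(V)+\|\mathsf v(V)\|_{\ell^2}+|\varepsilon|^{1/2}\|V'\|_{L^2}\lesssim\|F\|_Z .\tag{4.8}
$$

If $K=J$, the lemma is proved.

*Step 3: the scales between $\lambda$ and $|\varepsilon|$.* Let $K<J$, so that $2^{-K}\simeq|\varepsilon|$. By (4.8),

$$
|V(y)-V(0)|\lesssim(2^Ky)^{1/2}\|F\|_Z,\qquad|V(0)|\lesssim\|F\|_Z .\tag{4.9}
$$

We must improve the second bound by a factor $J-K$. Pair the equation with $\mu^2$. Since $\langle\mathcal L_0V,\mu^2\rangle=O(|V(0)|)$ and $\mathcal A$ is symmetric,

$$
|\langle\mathcal A\mu^2,V\rangle|\lesssim\|F\|_Z .
$$

Write $V=V(0)\zeta_K+V_1$ with $\zeta_K:=\zeta(2^Ky)$. By (3.9), $\mathsf f_j(\mathcal A\mu^2)\lesssim2^{-\alpha(j-J)_+}$. Hence (3.1), (4.8), and (4.9) give

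$$
|\langle\mathcal A\mu^2,V_1\rangle|\lesssim\int_{2^{-J}}^{\pi/2}|V_1|\,\frac{\mathrm dy}y+\sup_{j\ge J}\mathsf v_j(V_1)\lesssim\|F\|_Z .
$$

Next apply (3.11) with $\omega=\mu^{-2}$ to the functions $1$ and $\mu^2\zeta_K$. The error is $O(L^{-1}\sqrt L\sqrt L)=O(1)$. With Proposition 3.3 we get

$$
\langle\mathcal A\mu^2,\zeta_K\rangle=\int\frac{\zeta h}d\,\mu^2\zeta_K+O(1)\ge c(J-K)-C .
$$

It follows that $(J-K)|V(0)|\lesssim\|F\|_Z$. Together with (4.8) and (4.9), this gives $\|\mathsf o(V)\|_{\mathfrak s}\lesssim\|F\|_Z$. Lemma 4.3 concludes the proof. ∎

### 4.3. Bounded frequencies

**Lemma 4.5.** *If $v\in H^1(I)$, $v(0)=0$, and $\int v=0$, then*

$$
\operatorname{Re}\int\big(q|v'|^2+q_1v'\bar v+q_0|v|^2\big)\gtrsim\|v'\|_{L^2}^2 .
$$

*Proof.* On the cap, put $v_n:=v/\mathfrak l$ and let $\nabla_\Gamma$ denote the derivative in arclength. The variation formula for the curvature gives

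$$
2\int\big(q^\circ|v'|^2+q_0^\circ|v|^2\big)=\int_\Gamma\big(|\nabla_\Gamma v_n|^2-\kappa^2|v_n|^2\big).
$$

The arc $\Gamma$ has length $2\Theta/\kappa<2\pi/\kappa$. The function $v_n$ has mean zero and vanishes at both ends. By Wirtinger's inequality the form is positive unless $v=0$.

By (4.2) and Hardy's inequality, the terms with $q_1$ and $q_0-q_0^\circ$ are $O(L^{-1})\|v'\|_{L^2}^2$. Suppose that the lemma fails along a sequence with $\lambda\to0$, $a$ convergent, and $\|v'\|_{L^2}=1$. Since $q\to q^\circ$ pointwise and boundedly, lower semicontinuity shows that every weak $H^1$ limit of the $v$ is zero. Then $\int q|v'|^2\to0$, which contradicts $q\simeq1$. ∎

*Proof of Proposition 4.2.* Let $F=(z\mathcal A+\tilde{\mathcal L})w$.

*Large $z$.* Lemma 4.4 with $\varepsilon=1/z$ and $V=zw$, together with (4.3) and (3.3), gives (4.5) with $\mathcal L_0$ in place of $\tilde{\mathcal L}$. By (4.4) and (3.3),

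$$
\|(\tilde{\mathcal L}-\mathcal L_0)w\|_Z\lesssim\|w\|_{X_0}+L|w(0)|\lesssim\|w\|_{X_0}+L^{-1}\|w\|_{X_1}.
$$

This can be absorbed for $|z|\ge z_0$, with $z_0$ independent of $\lambda$.

*Bounded $z$.* Let $|z|\le z_0$. Put $v:=w-w(0)\sigma/a$ and $\nu:=(z+1)w(0)/a$. Then $v(0)=v'(0)=0$, $\int v=0$, and

$$
z\mathcal Av+Q\mathcal Lv+\nu\mathcal A\sigma=F .\tag{4.10}
$$

Pair (4.10) with $\bar v$ and take real parts. We have $|y\mathcal A\sigma|\lesssim1$ by (3.9), and $\int|v|/y\lesssim\|v'\|_{L^2}$. Lemma 4.5 thus gives $\|v'\|_{L^2}\lesssim\|F\|_Z+|\nu|$.

Since $\mathsf v_j(v)\lesssim2^{-j}\|v\|_{X_1}$, interpolation on finitely many $I_j$ yields, for every $\delta>0$,

$$
\|v\|_{X_0}\le\delta\|v\|_{X_1}+C_\delta\big(\|F\|_Z+|\nu|\big).\tag{4.11}
$$

Now pair (4.10) with $\mu^2$. We have $\langle\mathcal L_0v,\mu^2\rangle=0$. Proposition 3.3 and (3.3) give

$$
\langle\mathcal A\sigma,\mu^2\rangle=a\int\mu^2\zeta h/d+O(1)\gtrsim L .
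$$

Using (4.4), and then (4.3) in (4.10), we obtain

$$
L|\nu|+\|v\|_{X_1}\lesssim\|F\|_Z+\|v\|_{X_0}.
$$

Insert (4.11), choose $\delta$ small, and then take $L$ large. This gives $L|\nu|+\|v\|_{X_1}\lesssim\|F\|_Z$. Since $|z+1|\ge1$, (4.5) follows.

*Invertibility.* The maps $\mathcal L_0:X_1\to Z$ and $Q:Z\to QZ$ have Fredholm index one, and $Y_1$ has codimension two in $X_1$. Hence $Q\mathcal L_0:Y_1\to QZ$ has index zero. The operator $z\mathcal A+\tilde{\mathcal L}$ is a compact perturbation of it and is injective by (4.5), so it is invertible.

The operator $\mathcal A$ is injective by (3.10). Given $F\in QZ$, solve $(n\mathcal A+\tilde{\mathcal L})w_n=F$ for $n\in\mathbb N$. By (4.5), a subsequence of $nw_n$ converges in $C^2_{\rm loc}(0,\pi)$ to some $V\in Y_0$ with $\|V\|_{X_0}\lesssim\|F\|_Z$. Also $w_n\to0$ uniformly and in $C^2_{\rm loc}$, so $\tilde{\mathcal L}w_n\to0$ locally. For smooth $W$ vanishing near $0$, (3.1) gives $\langle\mathcal AW,nw_n\rangle\to\langle\mathcal AW,V\rangle$. By symmetry, $\mathcal AV=F$. ∎

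## 5. Proof of the main result

### 5.1. The flow near one Cox–Voinov profile

By Propositions 3.2 and 4.2 and a Neumann series, $\mathcal A(\rho):Y_0\to QZ$ is uniformly invertible on an $X_1$-ball of fixed radius about $\rho_a$. There (3.8) becomes

$$
\partial_t\rho=U\sigma-\mathcal A(\rho)^{-1}\mathcal N(\rho).
$$

By (4.5), the operator $\tilde B:=-\mathcal A^{-1}\tilde{\mathcal L}$ is sectorial in $Y_0$ with domain $Y_1$, and $\|e^{t\tilde B}\|_{Y_1\to Y_1}\le Ce^{-ct}$, with uniform constants. The domain need not be dense; see [Lu, Ch. 2].

We now remove the artificial damping and set

$$
Bw:=\tilde Bw+\frac{w(0)}a\sigma=-\mathcal A^{-1}Q\mathcal L\Big(w-\frac{w(0)}a\sigma\Big).
$$

By (3.3), $B$ is also uniformly sectorial. Since $B\sigma=0$, differentiation verifies

$$
e^{tB}w=e^{t\tilde B}w+\frac\sigma a\int_0^t(e^{t'\tilde B}w)(0)\,\mathrm dt' .
$$

Consequently,

$$
\|e^{tB}w\|_{X_1}\le C\big(e^{-ct}+L^{-1}\big)\|w\|_{Y_1}.\tag{5.1}
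$$

For $v=\rho-\rho_a\in Y_1$ the equation reads

$$
\partial_tv=U\sigma+Bv+\mathcal G(v),\qquad\mathcal G(v):=-\mathcal A(\rho_a+v)^{-1}\mathcal N(\rho_a+v)-Bv .\tag{5.2}
$$

Lemma 4.1 and $|v(0)|\le\|v\|_{Y_1}/L$ give $\|\mathcal G(0)\|_{X_0}\lesssim|U|$ and $\|D\mathcal G(0)\|_{Y_1\to Y_0}\lesssim1/L$. By Cauchy's estimates, the second and third derivatives of $\mathcal G$ are uniformly bounded with respect to the weaker norm of $X_1$, on an $X_1$-ball of fixed radius.

For a Banach space $Y$ and a time interval $(0,T']$, let $\mathcal C(Y)$ be the space with norm

$$
\sup_t\|v(t)\|_Y+\sup_{0<t'<t}\Big(\frac{t'}{t-t'}\Big)^{1/2}\|v(t)-v(t')\|_Y .
$$

For $v_1,v_2$ small in $\mathcal C(X_1)$, the bounds on $\mathcal G$ imply

$$
\|\mathcal G(v_1)-\mathcal G(v_2)\|_{\mathcal C(Y_0)}\lesssim\frac1L\|v_1-v_2\|_{\mathcal C(Y_1)}+\Big(\sum_{i=1,2}\|v_i\|_{\mathcal C(X_1)}\Big)\|v_1-v_2\|_{\mathcal C(X_1)}.\tag{5.3}
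$$

We use the following maximal-regularity theorem for sectorial operators [Lu, §4.3]. For $w_0\in Y_1$ and $H\in\mathcal C(Y_0)$, the problem $\partial_tw=Bw+H$, $w|_{t=0}=w_0$ has a unique classical solution that is continuous in $Y_0$ at $t=0$, and

$$
\|w\|_{\mathcal C(Y_1)}\le C\big(\|w_0\|_{Y_1}+\|H\|_{\mathcal C(Y_0)}\big).\tag{5.4}
$$

The constant depends only on an upper bound for $T'$ and on the sectoriality and graph-norm constants.

**Proposition 5.1.** *For every $T\ge1$ there is $C_T$ such that the following holds if $\lambda$ and $E_0:=E(0)$ are small depending on $T$. Let $a=a(0)$ and $U=U(a)$. Then there is a solution on $[0,2T]$ with*

$$
E(t)+t\|\partial_t\rho\|_{X_1}+tL\,|\dot a(t)-U|\le C_T(E_0+|U|),\tag{5.5}
$$

$$
|a(t)-a|\le C_T(|U|+E_0/L),\tag{5.6}
$$

$$
E(t)\le Ce^{-ct}E_0+C_T\big(|U|+E_0/L+E_0^2\big),\tag{5.7}
$$

*where $C$ and $c$ do not depend on $T$.*

*Proof.* Write $\rho=\rho_a+tU\sigma+w$. The initial value $w_0$ vanishes at $y=0$, so $\|w_0\|_{Y_1}=E_0$. To obtain time derivatives we use Angenent's parameter trick [An]. For complex $\tau$ near $1$ we solve

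$$
\partial_tw=Bw+(\tau-1)Bw+\tau\,\mathcal G(\tau tU\sigma+w),\qquad w|_{t=0}=w_0 .
$$

For $\tau=1$ this is (5.2). By (5.3),

$$
\|\mathcal G(\tau tU\sigma+w)\|_{\mathcal C(Y_0)}\le C_T\big(|U|+L^{-1}\|w\|_{\mathcal C(Y_1)}+\|w\|_{\mathcal C(Y_1)}^2\big).
$$

By (5.3) and (5.4), the associated solution map is a contraction on a ball of radius $C_T(E_0+|U|)$ in $\mathcal C(Y_1)$, for all $|\tau-1|\le c_T$. Its fixed point $w^\tau$ is holomorphic in $\tau$ and real for real $\tau$.

For real $\tau\le1$, uniqueness gives $w^\tau(t)=w^1(\tau t)$. Hence $w:=w^1$ is smooth in $t>0$ with values in $Y_1$, and Cauchy's estimate in $\tau$ gives

$$
\|w(t)\|_{Y_1}+t\|\partial_tw(t)\|_{Y_1}\le C_T(E_0+|U|).
$$

At $y=0$ we have

$$
\tfrac12a(t)^2=\tfrac12a^2+tUa+w(t,0),\qquad a(t)\dot a(t)=Ua+\partial_tw(t,0).
$$

Since the $Y_1$ norm contains the factor $L$, this proves (5.6) and the bound for $\dot a$ in (5.5). The other bounds in (5.5) follow from $\partial_t\rho=U\sigma+\partial_tw$ and

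$$
E(t)\le\|w(t)\|_{X_1}+C_T(|U|+E_0/L).
$$

Finally, (5.4) gives $\|w-e^{tB}w_0\|_{\mathcal C(Y_1)}\le C_T(|U|+E_0/L+E_0^2)$. With (5.1), this yields (5.7). ∎

### 5.2. Iteration

*Proof of Theorem 2.1.* We apply the preceding results on a compact interval $\mathcal K'$ that contains $\mathcal K$ in its interior.

*Uniqueness.* Suppose that two solutions agree at time $t_0$, with $a=a(t_0)\in\mathcal K'$, and that the left-hand side of (2.5) is at most $\delta_1$ for both. Shift $t_0$ to $0$. On a short interval, their differences $v_1,v_2$ from $\rho_a$ satisfy $\|v_i\|_{\mathcal C(X_1)}\lesssim\delta_1$. They are continuous in $Y_0$ at the initial time, because $X_1\subset X_0$ is compact. By (5.3) and (5.4),

$$
\|v_1-v_2\|_{\mathcal C(Y_1)}\lesssim(L^{-1}+\delta_1)\|v_1-v_2\|_{\mathcal C(Y_1)}.
$$

We fix $\delta_1$ so small that this forces $v_1=v_2$ for large $L$.

*Global existence.* Fix $T\ge1$ with $Ce^{-cT}\le\frac14$ in (5.7). We apply Proposition 5.1 at the times $nT$. By uniqueness, the resulting solutions agree where they overlap.

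Put $E_n:=E(nT)$ and $U_n:=|U(a(nT))|$. As long as $E_n$ is small and $a(nT)\in\mathcal K'$, (5.6) and (5.7) give

$$
E_{n+1}\le\tfrac12E_n+C_1U_n,\qquad|U_{n+1}-U_n|\le\frac{C_1}L(U_n+E_n).
$$

For large $L$ this implies $E_{n+1}-4C_1U_{n+1}\le\frac58(E_n-4C_1U_n)$, and therefore

$$
E_n\le\big(\tfrac58\big)^nE_0+4C_1U_n .
$$

Since $U_n\lesssim1/L$, the numbers $E_n$ remain small if $\delta_0$ and $\lambda_0$ are small.

We use (5.5) and (5.6) from the $n$-th step on $[nT+1,(n+1)T+1]$, and from the initial step also on $(0,1]$. This gives (2.5) and

$$
|\dot a-U(a)|\le\frac CL\big(|U(a)|+e^{-ct}E(0)\big)\qquad\text{for }t\ge1 .\tag{5.8}
$$

On $\mathcal K'$ we have $\frac{\mathrm dU}{\mathrm da}\le-c/L$, and $U(a_{\rm Y})=0$. In particular $\bar a$ stays in $\mathcal K$. The error $D(t):=|a(t)-\bar a(t/L)|$ is $O(1/L)$ on $[0,1]$ by (5.6). For almost every $t\ge1$, (5.8) gives

$$
\dot D\le-\frac cL\,D+\frac CL\Big(\frac1L+e^{-ct}\Big).
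$$

Hence $D\le C/L$, with $C$ independent of time. For large $L$ the half-width therefore stays a fixed distance inside $\mathcal K'$, and the iteration continues forever. This proves global existence, (2.5), and part (c).

*Convergence.* In the same way, (5.8) gives

$$
\frac{\mathrm d}{\mathrm dt}|a-a_{\rm Y}|\le-\frac cL|a-a_{\rm Y}|+\frac CLe^{-ct}.
$$

Thus $|a-a_{\rm Y}|\le Ce^{-ct/L}$. Since $\rho_{a_{\rm Y}}=\rho^\circ_{a_{\rm Y}}$ and $\|\partial_a\rho_a\|_{X_1}\lesssim1$, estimate (2.5) completes part (a).

*The Cox–Voinov law.* By (5.8), $|\dot a|\lesssim1/L$ and $|U(a)|\lesssim|\dot a|+e^{-ct}E(0)$ for $t\ge1$. Multiplying (5.8) by $L$ gives (2.6).

By (2.4) and the definition of $E$, we have $|\vartheta(t,y)-\vartheta_{a(t)}(y)|\lesssim y+E(t)$ for $y\le\frac12$. Insert this into (2.3), and replace $U(a)$ by $\dot a$ using (5.8) and $\ln(1+y/\lambda)\le L$. This gives (2.7). ∎

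## Appendix A. The flow in a moving wedge

We recall the flow of Huh and Scriven [HS] and verify that its normal stress is given by Cox's function (1.3).

Let $(r,\varphi)$ be polar coordinates at the contact point, with $\varphi$ measured from the wetted part of the solid. The interface $\{\varphi=\theta\}$ advances with unit speed. A stream function $r\mathsf F(\varphi)$ solves the no-slip problem if $(\partial_\varphi^2+1)^2\mathsf F=0$ in each phase and

- $\mathsf F=\mathsf F'=0$ on the solid,
- $\mathsf F(\theta)=\sin\theta$,
- $\mathsf F'$ and $\eta(\mathsf F''+\mathsf F)$ are continuous at $\theta$.

If $\Lambda=0$, the last condition reduces to $(\mathsf F''+\mathsf F)(\theta)=0$. These are the Euler–Lagrange conditions for minimizing $\int_0^\pi\eta(\mathsf F''+\mathsf F)^2\,\mathrm d\varphi$ under the first two constraints.

The normal viscous stress vanishes, and the pressure is $\eta(\mathsf F''+\mathsf F)'/r$. Integration by parts therefore shows that the minimum equals $rN\sin\theta$.

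The function $\mathsf H:=\sin\varphi-\mathsf F$ vanishes at $0,\theta,\pi$, with slopes $1$, an unknown $u$, and $-1$. On an interval of length $\theta$, the solution with zero end values and end slopes $u_0,u_1$ satisfies

$$
\int_0^\theta(\mathsf H''+\mathsf H)^2=\frac2{\Delta}\big[A\,(u_0^2+u_1^2)+2\mathsf B\,u_0u_1\big],\qquad\mathsf B:=\sin\theta-\theta\cos\theta .
$$

This is checked on the even and the odd solution about the midpoint. Let hats denote evaluation at $\hat\theta=\pi-\theta$. Adding the two phases and minimizing over $u$ gives

$$
rN\sin\theta=2\,\frac{(A/\Delta+\Lambda\hat A/\hat\Delta)^2-(\mathsf B/\Delta-\Lambda\hat{\mathsf B}/\hat\Delta)^2}{A/\Delta+\Lambda\hat A/\hat\Delta}.
$$

The identities $A^2-\mathsf B^2=\Delta\sin^2\theta$ and $A\hat A+\mathsf B\hat{\mathsf B}=(\theta\hat\theta+\sin^2\theta)\sin^2\theta$ reduce this to $N=f(\theta)/r$. At height $y=r\sin\theta$, and with viscosity $\eta/(2\rho_j)$, this is the value $h/y$ used in Proposition 3.3.

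In each phase, $\mathsf F$ is a combination of $\sin\varphi$, $\cos\varphi$, $\varphi\sin\varphi$, and $\varphi\cos\varphi$, with coefficients analytic in $\theta$. In the coordinates of §3.4 we have $r\sin\varphi=y$ and $r\cos\varphi=-x-p_jy$. The solution, its bounds, and the formula for its stress thus extend to complex $p_j$ near any compact real interval.
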